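\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{question}[theo]{Question}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Tr}{{\rm Tr}}

\begin{document}
\title{Abel-Jacobi invariants and stable irrationality\\ of cyclic cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that the cyclic triple cover of $\mathbb{P}^3$ branched along a very general cubic surface has no integral cohomological decomposition of the diagonal. It is thus neither stably nor retract rational, and its intermediate Jacobian violates the integral Hodge conjecture. In the same $4$-dimensional family, the diagonal decomposes along a dense union of hypersurfaces. The matroidal degenerations used by Engel, de Gaay Fortman and Schreieder for the very general cubic threefold do not exist in this family. We use instead the Abel-Jacobi map for $1$-cycles on the intermediate Jacobian, and this also gives a short proof of their theorem.
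\end{abstract}

\section{Introduction}

A smooth complex projective variety $Y$ has a {\it Chow decomposition of the diagonal} if
\begin{equation}\label{decomp}
\Delta_Y=Y\times y+Z\quad{\rm in}\ CH(Y\times Y),
\end{equation}
where $y\in Y$ and $Z$ is supported on $D\times Y$ for some closed $D\varsubsetneq Y$. It has an {\it integral cohomological decomposition} if (\ref{decomp}) holds in $H^*(Y\times Y,\Z)$. Stably rational and retract rational varieties have both properties. For threefolds, Voisin \cite{V13} related the second property to the Abel-Jacobi map and to the {\it minimal class}
$$\mu=\frac{\theta^{g-1}}{(g-1)!}\in H_2(J(Y),\Z),\qquad g=\dim J(Y),$$
of the intermediate Jacobian $(J(Y),\theta)$. For cubics she later obtained a complete criterion.

\begin{theo}[{\cite{V17}}]\label{voisin}
For a smooth cubic threefold $Y$, the existence of a Chow decomposition of the diagonal, the existence of an integral cohomological decomposition, and the algebraicity of $\mu$ are equivalent.
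\end{theo}

As $J(Y)$ is a Prym variety, $2\mu$ is algebraic, so the problem is whether an odd multiple of $\mu$ is algebraic. This holds along countably many subvarieties of codimension $\leq 3$ of the moduli space \cite{V17}, and for almost diagonal cubics \cite{CT}. Some smooth cubic threefolds are even stably rational \cite{TZ}. In the other direction, one has the following result.

\begin{theo}[Engel-de Gaay Fortman-Schreieder {\cite{EGS}}]\label{egs}
If $Y$ is a very general cubic threefold, $\mu$ is not algebraic.
\end{theo}

The proof in \cite{EGS} needs a degeneration whose vanishing cycles form a regular matroid which is not cographic. Such a degeneration has toric rank at least $4$, and for cubics it is found near the Segre cubic.

\begin{question}\label{question}
Can the decomposition of the diagonal fail in a family of cubic threefolds which has no such degeneration? Can it fail although it holds along a dense set of hypersurfaces of the base?
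\end{question}

The second part is suggested by cubic fourfolds, whose diagonal decomposes along a dense set of Hassett divisors \cite{V17}, while the very general one is expected to be stably irrational. We answer both parts affirmatively. A cubic threefold is {\it cyclic} if it has an equation
$$x_4^3=F(x_0,x_1,x_2,x_3).$$
These threefolds are the ones through which Allcock, Carlson and Toledo \cite{ACT} uniformize the moduli space of cubic surfaces by the $4$-dimensional ball. Their monodromy lies in $U(4,1)$, so all their degenerations have toric rank $\leq2$. Our main result is the following.

\begin{theo}\label{main}
Let $Y$ be a very general cyclic cubic threefold. Then no odd multiple of $\mu$ is algebraic on $J(Y)$. Hence $Y$ has no integral cohomological decomposition of the diagonal, and it is neither stably rational nor retract rational.
\end{theo}

Since algebraic classes specialize, Theorem \ref{main} implies Theorem \ref{egs}. Our proof does not use \cite{EGS}, and involves neither matroids nor machine computations. It also shows that one cube added to the Fermat equation is enough to destroy the decomposition of the diagonal.

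\begin{coro}\label{sixcubes}
If $\lambda_0,\dots,\lambda_3\in\C$ are algebraically independent over $\Q$, the cubic threefold
$$x_4^3=\lambda_0x_0^3+\lambda_1x_1^3+\lambda_2x_2^3+\lambda_3x_3^3+(x_0+x_1+x_2+x_3)^3$$
has no decomposition of the diagonal.
\end{coro}

Theorem \ref{main} is deduced from a statement on the Abel-Jacobi map. Denote by $\omega$ the automorphism of $J(Y)$ induced by a generator of the covering group.

\begin{theo}\label{ajtheo}
Let $Y$ be a very general cyclic cubic threefold, and let $z$ be an $\omega$-invariant $1$-cycle homologous to $0$ on $J(Y)$. Then $AJ(z)$ is a torsion point of odd order.
\end{theo}

Our last result is much easier, and shows how little room Theorem \ref{main} leaves. The {\it degree} of an abelian subvariety $B$ of dimension $b$ is $\theta^b\cdot B/b!$.

\begin{theo}\label{positive}
(i) A smooth cubic threefold $Y$ has a Chow decomposition of the diagonal if $J(Y)$ contains an abelian subvariety $B\neq0,\,J(Y)$ of odd degree.

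(ii) In the moduli space of smooth cyclic cubic threefolds, this happens along countably many hypersurfaces, whose union is dense in the classical topology.

(iii) A smooth cubic threefold with a nontrivial automorphism of odd order is cyclic or has a Chow decomposition of the diagonal.
\end{theo}

Here is the idea of the proof of Theorem \ref{main}. By Theorem \ref{ajtheo}, an algebraic odd multiple of $\mu$ would have a canonical, hence monodromy invariant, lift to Deligne cohomology. Such a lift determines an invariant trilinear form on $H_1(J(Y),\Z/2)$, and a computation with three vectors shows that there is no such form.

\begin{rema}{\rm Several ingredients come from earlier work. Proving that Abel-Jacobi invariants are torsion by an infinitesimal argument is the method of Green, Voisin and Nori \cite{Green}, \cite{Nori}. The constancy of the $\omega$-invariant part of the intermediate Jacobian was used for Picard curves by Laga and Shnidman \cite{LS}. Combining a degeneration with monodromy to control torsion in $H^3$ is the strategy of Bloch-Esnault \cite{BE} and Totaro \cite{Totaro}, who use $p$-adic degenerations. We use instead the degeneration of an elliptic factor, an idea of Gabber \cite{Gabber}, also used in \cite{BO}. The real form of the Abel-Jacobi map is Harris's harmonic volume \cite{Harris}. The case $\dim B=2,\,3$ of Theorem \ref{positive}, (i) is the odd isogeny argument of \cite{V17}.}
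\end{rema}

\begin{rema}{\rm Very general hypersurfaces of degree $\geq4$ are now known to be stably irrational in all dimensions \cite{Hotchkiss}, \cite{BBPZ}. The main remaining problem is that of cubics of dimension $\geq4$, and we do not solve it here.}
\end{rema}

Section \ref{secprel} describes the abelian varieties involved and their Abel-Jacobi maps. Theorem \ref{ajtheo} is proved in section \ref{secaj}, and the other statements in section \ref{secdecomp}.

\section{Preliminaries on cyclic cubic threefolds and Abel-Jacobi invariants}\label{secprel}

Let $\omega=e^{2i\pi/3}$ and $\cO=\Z[\omega]$. Let $\Lambda=\cO^5$, with basis $e_0,\dots,e_4$, Hermitian form
$$h(x,y)=-x_0\bar y_0+x_1\bar y_1+\dots+x_4\bar y_4,$$
and unimodular alternating form $\theta(x,y)=(h(y,x)-h(x,y))/\sqrt{-3}$. We denote by $\Gamma$ the unitary group of $(\Lambda,h)$, by $\T$ the real torus $\C^5/\Lambda$, and by $\B\subset\mathbb{P}^4$ the ball of negative lines. For $\ell\in\B$, let $I_\ell$ be the complex structure on $\Lambda_\R=\C^5$ equal to $-i$ on $\ell$ and to $i$ on $\ell^\perp$. Then
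$$A_\ell=(\T,I_\ell,\theta)$$
is a principally polarized abelian fivefold, depending holomorphically on $\ell$. Each $g\in\Gamma$ induces an isomorphism $A_\ell\cong A_{g\ell}$. In particular, the scalars $\omega$ and $-1$ act on every $A_\ell$.

\begin{theo}[{\cite[section 2]{ACT}}]\label{act}
The intermediate Jacobians of smooth cyclic cubic threefolds, with their polarization and the action of the covering group, are exactly the $A_\ell$ for which $\ell$ is orthogonal to no $r\in\Lambda$ with $h(r,r)=1$. This identifies the moduli space of smooth cubic surfaces with a dense open subset of $\Gamma\backslash\B$.
\end{theo}

We will view cycles on all the $A_\ell$ as topological cycles in the fixed torus $\T$. We have $H_k(\T,\Z)=\bigwedge^k_\Z\Lambda$, and $\mu=\sum a_i\wedge b_i$ for a symplectic basis $(a_i,b_i)$. Put
$$J=\textstyle\bigwedge^3_\R\Lambda_\R\big/\bigwedge^3_\Z\Lambda .$$
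If $z=\partial W$ is a smooth singular $2$-cycle in $\T$, integration of constant $3$-forms over $W$ defines a point $AJ(z)\in J$. This does not involve a complex structure. When $z$ is an algebraic $1$-cycle on $A_\ell$, it is the usual Abel-Jacobi invariant, $J$ being the real torus underlying $(F^2H^3(A_\ell))^*/H_3(A_\ell,\Z)$.

The surjection $\bigwedge^3_\Z\Lambda\rightarrow\bigwedge^3_\cO\Lambda$ induces a $\Gamma$-equivariant homomorphism
$$\pi:J\rightarrow K:=\textstyle\bigwedge^3_\C\C^5\big/\bigwedge^3_\cO\Lambda,$$
and we set $\nu(z)=\pi(AJ(z))$.

\begin{lemm}\label{kernel}
The kernel of $\pi$ on the fixed subgroup $J^\omega$ is a finite $3$-group.
\end{lemm}

{\bf Proof.} Write $\bigwedge^3_\Z\Lambda[1/3]=V'\oplus V''$, where $\omega=1$ on $V'$ and $\omega-1$ is invertible on $V''$. The eigenvalues of $\omega$ on $\Lambda\otimes_\Z\C$ are $\omega$ and $\bar\omega$, each with multiplicity $5$, so $V'$ has rank $2\binom53=20$. As $\omega$ acts trivially on $\bigwedge^3_\cO\Lambda$, which also has rank $20$ over $\Z$, the surjection above kills $V''$ and maps $V'$ isomorphically onto $\bigwedge^3_\cO\Lambda[1/3]$. Hence $\pi$ is injective on $J^\omega\otimes\Z[1/3]$. The kernel is thus a closed subgroup of $J$ consisting of $3$-power torsion points, so it is finite.
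\cqfd

The relative Chow space of pairs of effective $1$-cycles in the $A_\ell$ has countably many irreducible components, each proper over $\B$. We call $\ell$ {\it very general} if it lies in the image of no component which fails to dominate $\B$. By a {\it family of cycles} $(Z_s)_{s\in T}$, we mean the differences of the pairs parameterized by a holomorphic map from a connected complex manifold $T$ to this Chow space, where $T\rightarrow\B$ is proper and surjective. Resolving the dominating components, we see that any $1$-cycle on a very general $A_\ell$ belongs to a family of cycles. We denote by $T^0\subset T$ a dense Zariski open subset on which $T\rightarrow\B$ is submersive, and over which the normalizations of the curves involved form smooth families. The group $\Gamma$ transforms families of cycles into families of cycles, preserving degrees.

\section{On the image of the Abel-Jacobi map}\label{secaj}

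{\bf Proof of Theorem \ref{ajtheo}.} We will use two lemmas, whose proofs are postponed to the end of the section.

\begin{lemm}\label{rigid}
For any family $(z_s)_{s\in T}$ of cycles homologous to $0$, the point $\nu(z_s)\in K$ is independent of $s$.
\end{lemm}

\begin{lemm}\label{elliptic}
Let $S$ be an abelian surface. For all elliptic curves $E$ outside a countable set of isomorphism classes, the following holds. Let $z$ be a $1$-cycle homologous to $0$ on $E\times S$, such that
$$AJ(z)=\tfrac12\,y\quad{\it for\ some}\ y\in H_1(E,\Z)\otimes H_2(S,\Z).$$
Then there is a nonzero linear form $\lambda:H_1(E,\Z)\rightarrow\Z/2$ such that $\lambda(y)\in H_2(S,\Z/2)$ is the reduction of an algebraic class.
\end{lemm}

For very general $\ell$, let $R\subset K$ be the image by $\nu$ of the group of $1$-cycles homologous to $0$ on $A_\ell$. By Lemma \ref{rigid}, $R$ is the set of the constants attached to the families of cycles homologous to $0$. Thus $R$ does not depend on $\ell$ and is stable under $\Gamma$. Furthermore, each element of $R$ is of the form $\nu(z)$ on {\it every} $A_\ell$, $\ell\in\B$. By Lemma \ref{kernel}, it suffices to show that $R$ is a torsion group without element of order $2$.

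\medskip
{\it The group $R$ is torsion.} Let $v\in R$ come from a family of differences of effective cycles of degree $d$. The same is then true of $gv$ for any $g\in\Gamma$. On a very general $A_\ell$, the pairs of homologous effective cycles of degree $d$ form finitely many irreducible families, and $\nu$ is constant on each of them by Lemma \ref{rigid}. So the orbit $\Gamma v$ is finite, and $v$ is fixed by a subgroup $\Gamma'$ of finite index. A lift $\tilde v\in\bigwedge^3_\C\C^5$ of $v$ satisfies
$$(g-1)\tilde v\in\textstyle\bigwedge^3_\cO\Lambda\quad{\rm for\ all}\ g\in\Gamma'.$$
By the Borel density theorem for the lattice $\Gamma'\cap SU(4,1)$, the operators $g-1$ have no common kernel. As they are defined over $\Q$, the vector $\tilde v$ is rational, that is, $v$ is torsion.

\medskip
{\it The group $R$ has no element of order $2$.} We have $\cO/2=\F_4$ and
$$K[2]=\bigoplus_{i<j<k}\F_4\cdot\tfrac12\,e_i\wedge e_j\wedge e_k.$$
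Let $D\subset\Gamma$ be the group of diagonal matrices whose entries are cube roots of unity. The ten summands are simple $\F_2[D]$-modules. They are pairwise non isomorphic, because the factors of $D$ acting nontrivially on a summand are those with indices $i,j,k$. So if $R[2]\neq0$, it contains one of the summands. As $\Gamma$ contains the permutations of $e_1,\dots,e_4$, we then have
$$v:=\tfrac12\,e_i\wedge e_3\wedge e_4\in R\quad{\rm for}\ i=0\ {\rm or}\ i=1.$$
The $2$-torsion point
$$x=\frac12\sum_{k=0}^2\,\omega^ke_i\wedge\omega^ke_3\wedge\omega^ke_4\in J^\omega$$
satisfies $\pi(x)=3v=v$. For any $\ell\in\B$, choose a cycle $z$ on $A_\ell$ with $\nu(z)=v$. By Lemma \ref{kernel}, $AJ(z+\omega_*z+\omega^2_*z)-x$ is killed by a power of $3$. Multiplying by this power, we find that $x$ is the Abel-Jacobi invariant of an algebraic $1$-cycle on $A_\ell$.

We now take $\ell$ in the disc of negative lines of $\C e_0\oplus\C e_1$. On this plane, $I_\ell$ belongs to $SU(1,1)$, so it has the form
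$$(x_0,x_1)\mapsto(\alpha x_0+\beta x_1,\ \bar\beta x_0+\bar\alpha x_1).$$
The real linear map $(x_0,x_1)\mapsto w=x_0+\bar x_1$ intertwines this transformation with $w\mapsto\alpha w+\beta\bar w$, which is the usual isomorphism $SU(1,1)\cong SL_2(\R)$. Thus $I_\ell$ induces a complex structure on the real torus $\C/\cO$. We get an elliptic curve $E_\ell$, and every elliptic curve occurs as $\ell$ varies in the disc. Let $S=\C^2/\cO^2$, with its standard complex structure. The map
$$q:A_\ell\rightarrow E_\ell\times S,\qquad(x_0,\dots,x_4)\mapsto(x_0+\bar x_1,\,x_3,\,x_4)$$
is a morphism of abelian varieties. Hence $q_*x=\frac12y$ is the Abel-Jacobi invariant of an algebraic $1$-cycle on $E_\ell\times S$, where
$$y=\sum_{k=0}^2\omega^{\pm k}\otimes c_k,\qquad c_k=\omega^ke_3\wedge\omega^ke_4\in H_2(S,\Z),$$
the sign being $+$ for $i=0$ and $-$ for $i=1$.

A nonzero linear form $\lambda:\cO\rightarrow\Z/2$ vanishes on exactly one of $1,\omega,\omega^2$, so $\lambda(y)=c_j+c_k$ with $j\neq k$. The scalar $\omega$ acts on $S$. It fixes every class of type $(1,1)$, hence every algebraic class. On the other hand it permutes cyclically $c_0,c_1,c_2$, which are distinct modulo $2$, so it does not fix $c_j+c_k$ modulo $2$. This contradicts Lemma \ref{elliptic}.
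\cqfd

It remains to prove the two lemmas.

\medskip
{\bf Proof of Lemma \ref{rigid}.} The point $\nu(\partial W)$ is given by the integrals over $W$ of the forms $\varphi\in\bigwedge^3{\rm Hom}_\C(\C^5,\C)$. A $\C$-linear form vanishing on $\ell$ has type $(1,0)$ on $A_\ell$. Hence every $\varphi$ lies in $F^2H^3(A_\ell)$, for all $\ell$, and $\varphi$ has type $(3,0)$ if it comes from $\C^5/\ell$. As normal functions are holomorphic, the first fact shows that $s\mapsto\nu(z_s)$ is a holomorphic map from $T$ to the fixed complex torus $K$.

On $T^0$, if $z_s=\partial W_s$ moves in $\T$ with velocity field $\xi$, the derivative of $\int_{W_s}\varphi$ is $\int_{z_s}\iota_\xi\varphi$. This vanishes when $\varphi$ has type $(3,0)$, since $\iota_\xi\varphi$ then has type $(2,0)$. So, at a point above $\ell$,
\begin{equation}\label{horizontal}
{\rm Im}\,d\nu\subset\ell\wedge\textstyle\bigwedge^2_\C\C^5.
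\end{equation}
Restrict $\nu$ to a local holomorphic section of $T^0\rightarrow\B$. Use coordinates $t_1,\dots,t_4$ on $\B$ such that $\ell$ is generated by $u=e_0+\sum t_ie_i$, and let $U=\langle e_1,\dots,e_4\rangle$. By (\ref{horizontal}),
$$\partial_i\nu=u\wedge\eta_i\quad{\rm with}\ \eta_i\in\textstyle\bigwedge^2U.$$
Differentiating $\partial_i\nu\wedge u=0$ gives $\partial_j\partial_i\nu\wedge u+\partial_i\nu\wedge e_j=0$. Therefore $\partial_i\nu\wedge e_j$ is symmetric in $i,j$, that is, $\eta_i\wedge e_j=\eta_j\wedge e_i$. The expression $\eta_i\wedge e_j\wedge e_k$ is thus symmetric in $i,j$ and antisymmetric in $j,k$, so it vanishes. As $\dim U=4$, the wedge pairing on $\bigwedge^2U$ is perfect, and we get $\eta_i=0$.

Hence $\nu$ is constant along all local sections. Their tangent spaces generate the tangent spaces of $T^0$, so $\nu$ is constant on $T^0$, and on $T$ by continuity.
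\cqfd

{\bf Proof of Lemma \ref{elliptic}.} Consider the relative Chow varieties of pairs of homologous effective $1$-cycles in the products of $S$ with the curves of the Legendre family. They have countably many components. On a resolution of each of them, the locus where $2\,AJ=0$ is algebraic, because it is the zero locus of an admissible normal function \cite{BP}. If $E$ avoids a countable set, the cycle $z$ lies on an irreducible component of one of these loci which dominates the base.

We thus get a smooth connected algebraic curve $C$, a non isotrivial family $\cE\rightarrow C$ of elliptic curves, and a codimension $2$ cycle $\mathcal{Z}$ on $\cE\times S$, whose normal function is the flat $2$-torsion section through $\frac12y$. The conclusion of the lemma is invariant under parallel transport along $C$, so we may check it on any fiber.

The $j$-invariant has a pole on the smooth completion of $C$. After a finite base change, the minimal model $\cE_\Delta\rightarrow\Delta$ over a small disc around this pole has as central fiber a cycle of $N\geq3$ rational curves $C_1,\dots,C_N$. We extend $\mathcal{Z}$ by taking its closure. Let
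$$\kappa\in H^2(\cE_\Delta,\Z)\otimes H^2(S,\Z)={\rm Hom}(H_2(\cE_\Delta,\Z),H^2(S,\Z))$$
be the corresponding K\"unneth component of $[\mathcal{Z}]$. The group $H_2(\cE_\Delta,\Z)$ is generated by the $[C_j]$, and $\kappa([C_j])$ is the class of the divisor $pr_{S*}(\mathcal{Z}\cdot(C_j\times S))$. Hence $\kappa$ maps to $0$ in $H^2(\cE_\Delta,\Z)\otimes Q$, where $Q$ is the free abelian group $H^2(S,\Z)/NS(S)$.

Let $\mathbb{H}$ be the local system on $\Delta^*$ with fiber $H=H^1(\cE_t,\Z)\cong H_1(\cE_t,\Z)$. The Leray spectral sequence gives an injection
$$H^1(\Delta^*,\mathbb{H})\otimes Q\hookrightarrow H^2(\cE_{\Delta^*},\Z)\otimes Q.$$
The cohomology class of the normal function of $\mathcal{Z}$ is, up to sign, the one deduced from $[\mathcal{Z}]$ by the Leray spectral sequence (see \cite[8.2.2]{Vbook}). Its component in $H^1(\Delta^*,\mathbb{H})\otimes Q$ therefore vanishes.

Let us compute this component. If $M$ is the monodromy, the group in question is the cokernel of $M-1$ on $H\otimes Q$, and the class of the section $\frac12y$ is represented by $\frac12(M-1)y$. By the Picard-Lefschetz formula, $(M-1)a=\pm N\langle a,\delta\rangle\delta$ for a primitive $\delta\in H$. The vanishing thus reads
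$$\tfrac N2\,\delta\otimes\langle y,\delta\rangle\in N\,\delta\otimes Q.$$
In other words, $\langle y,\delta\rangle\in NS(S)+2H^2(S,\Z)$, and we take for $\lambda$ the reduction modulo $2$ of $\langle\,\cdot\,,\delta\rangle$.
\cqfd

\section{The minimal class and the decomposition of the diagonal}\label{secdecomp}

\subsection{Symmetric cycles in a real torus}

Let $\cP$ be the group of smooth singular $2$-cycles in $\T$, modulo those which are homologous to $0$ and have trivial Abel-Jacobi invariant. There is a $\Gamma$-equivariant exact sequence
$$0\rightarrow J\rightarrow\cP\rightarrow\textstyle\bigwedge^2_\Z\Lambda\rightarrow0,$$
and an algebraic $1$-cycle on any $A_\ell$ has a class in $\cP$. Let $\cP^+$ be the subgroup fixed by $-1\in\Gamma$. As $-1$ acts by $-1$ on $J$, we have $\cP^+\cap J=J[2]$.

\begin{prop}\label{nofixed}
No element of $\cP^+$ whose homology class is an odd multiple of $\mu$ is fixed by $\Gamma$.
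\end{prop}

Put $\bar\Lambda=\Lambda/2\Lambda=\F_4^5$. We identify $a\in\bar\Lambda$ with the $\F_2$-linear form $\theta(a,\cdot)$, so that tensors over $\F_2$ become multilinear forms on $\bar\Lambda$. The class $\mu$ then becomes the form $\theta$. Since $\sqrt{-3}=1+2\omega$, we have $\theta=\Tr\circ h$ on $\bar\Lambda$, where $\Tr:\F_4\rightarrow\F_2$ is the trace.

\begin{lemm}\label{tau}
There is a $\Gamma$-equivariant homomorphism $\tau$ from $\cP^+$ to the space of symmetric $\F_2$-trilinear forms on $\bar\Lambda$ such that, if $p$ has homology class $c$,
$$\tau(p)(u,u,v)=c(u,v)\quad{\it for\ all}\ u,v\in\bar\Lambda.$$
\end{lemm}

{\bf Proof.} For $a,b\in\Lambda$, let $[a,b]\in\cP^+$ be the class of the map $(\R/\Z)^2\rightarrow\T$, $(s,t)\mapsto sa+tb$. Its homology class is $a\wedge b$, and we have $[b,a]=-[a,b]$ and $[a,a]=0$. The product of the triangle with vertices $0,\,a,\,a+a'$ and of the loop $b$ is a $3$-chain, which gives
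\begin{equation}\label{triangle}
[a+a',b]-[a,b]-[a',b]=\tfrac12\,a\wedge a'\wedge b\in J[2].
\end{equation}
On the other hand, define in $\bar\Lambda^{\otimes3}$
$$\tau_{a,b}=a^{\otimes3}+b^{\otimes3}+(a+b)^{\otimes3},$$
and let $\sigma(a\wedge a'\wedge b)$ be the sum of the six permutations of $a\otimes a'\otimes b$. Expanding, we find
\begin{equation}\label{cubic}
\tau_{a+a',b}-\tau_{a,b}-\tau_{a',b}=\sigma(a\wedge a'\wedge b).
\end{equation}

Choose a $\Z$-basis $(\epsilon_i)$ of $\Lambda$. Any $p\in\cP^+$ can be written in a unique way as $\sum_{i<j}n_{ij}[\epsilon_i,\epsilon_j]+\frac12x$, with $n_{ij}\in\Z$ and $x\in\bigwedge^3_{\F_2}\bar\Lambda$. We set
$$\tau(p)=\sum_{i<j}n_{ij}\tau_{\epsilon_i,\epsilon_j}+\sigma(x).$$
By (\ref{triangle}) and (\ref{cubic}), the symmetric function $(a,b)\mapsto\tau([a,b])-\tau_{a,b}$ is biadditive. It vanishes on pairs of basis vectors, hence identically. As the $[a,b]$ and $J[2]$ generate $\cP^+$, it follows that $\tau$ is equivariant. The last formula can be checked on these generators: we have $\sigma(x)(u,u,v)=0$ and $\tau_{a,b}(u,u,v)=a(u)b(v)+b(u)a(v)$.
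\cqfd

{\bf Proof of Proposition \ref{nofixed}.} By Lemma \ref{tau}, a fixed element would give a $\Gamma$-invariant symmetric trilinear form $t$ on $\bar\Lambda$ with
\begin{equation}\label{diag}
t(u,u,v)=\Tr\,h(u,v).
\end{equation}
Let $r\in\Lambda$ with $h(r,r)=\pm1$. Then $\Lambda=\cO r\oplus r^\perp$, and $\Gamma$ contains the map equal to $\omega$ on $\cO r$ and to the identity on $r^\perp$. If $v,w\in\bar\Lambda$ are $h$-orthogonal to $r$ and $\alpha\in\F_4$, the three values $t(\omega^k\alpha r,v,w)$ are therefore equal. Their sum is $0$, so
\begin{equation}\label{orth}
t(\alpha r,v,w)=0.
\end{equation}

We apply this to the $e_i$. If $i,j,k$ are not all equal, one of them occurs exactly once, and thus $t(\alpha e_i,\beta e_j,\gamma e_k)=0$. On $\F_4e_i$, which has dimension $2$ over $\F_2$, a symmetric trilinear form is determined by its values on triples with two equal entries. By (\ref{diag}),
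$$t(\alpha e_i,\alpha e_i,\gamma e_i)=\Tr(\alpha\gamma^2)=\Tr(\alpha^2\gamma).$$
We conclude that
\begin{equation}\label{formula}
t(u,v,w)=\Tr\Big(\sum_{i=0}^4u_iv_iw_i\Big).
\end{equation}

Now consider
$$r=(\omega,\omega,\omega,0,0),\qquad v=(1,\omega,\omega^2,0,0),\qquad w=(1,\omega^2,\omega,0,0).$$
We have $h(r,r)=1$ and $h(r,v)=h(r,w)=-2\omega$. So $t(r,v,w)=0$ by (\ref{orth}), whereas (\ref{formula}) gives $t(r,v,w)=\Tr(3\omega)=1$.
\cqfd

\subsection{Application: stable irrationality}

{\bf Proof of Theorem \ref{main}.} By Theorems \ref{act} and \ref{voisin}, we have to show that no odd multiple of $\mu$ is algebraic on a very general $A_\ell$. Otherwise, there is a family of cycles $(Z_s)_{s\in T}$ whose class is such a multiple. Replacing $Z_s$ by $Z_s+\omega_*Z_s+\omega_*^2Z_s$, we may assume that the $Z_s$ are $\omega$-invariant.

The cycles $Z_s-(-1)_*Z_s$ are $\omega$-invariant and homologous to $0$. Their image by $\nu$ is constant by Lemma \ref{rigid}, and has odd order by Theorem \ref{ajtheo}. By Lemma \ref{kernel}, after multiplying the family by an odd integer, we have $AJ(Z_s-(-1)_*Z_s)=0$ for all $s$. This says that the class $p_s\in\cP$ of $Z_s$ belongs to $\cP^+$. For $s_0\in T^0$, the difference $p_s-p_{s_0}$ depends continuously on $s\in T^0$ and lies in the finite group $J[2]$. As $T^0$ is connected, $p_s$ takes a constant value $p$ on $T^0$.

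Let $g\in\Gamma$. The transform of our family by $g$ has constant class $gp$ over $gT^0$. The images of $T^0$ and $gT^0$ are dense open subsets of $\B$, so they contain a common very general point $\ell$. Hence $gp-p$ is the Abel-Jacobi invariant of an $\omega$-invariant algebraic $1$-cycle on $A_\ell$, and it has odd order by Theorem \ref{ajtheo}. As it belongs to $\cP^+\cap J=J[2]$, it is zero. Thus $p$ is fixed by $\Gamma$, which contradicts Proposition \ref{nofixed}.
\cqfd

{\bf Proof of Corollary \ref{sixcubes}.} By Sylvester's pentahedral theorem, this family dominates the moduli space of cubic surfaces. So Theorem \ref{main} applies for very general $(\lambda_i)$, and in particular for one algebraically independent choice. Any two such choices are conjugate under ${\rm Aut}\,\C$, which preserves the existence of a Chow decomposition of the diagonal.
\cqfd

\subsection{Cubic threefolds whose diagonal decomposes}

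{\bf Proof of Theorem \ref{positive}.} (i) Let $d$ be the degree of $B$. The complementary abelian subvariety $B'$ also has degree $d$, and $B\cap B'$ has order $d^2$. The orthogonal decomposition $H_1(J(Y),\Q)=H_1(B,\Q)\oplus H_1(B',\Q)$ gives $\mu=\mu_B+\mu_{B'}$. By Theorem \ref{voisin}, it suffices to show that $d\mu_B$ and $d\mu_{B'}$ are algebraic, and by symmetry we only treat $B$.

Suppose $\dim B\leq3$. There is an isogeny of degree $d$ from $B$ to a principally polarized abelian variety $P$, whose polarization pulls back to $\theta_{\mid B}$. As $P$ is a product of Jacobians, its minimal class is algebraic, and the inverse image of this class is $d\mu_B$.

Suppose $\dim B=4$. Choose a real symplectic basis $(a_i,b_i)$ with $a_5,b_5\in H_1(B',\R)$. The divisor $B$ has class $d\,a_5^*\wedge b_5^*$. The Fano surface of lines of $Y$ has class $\theta^3/3!$ in $J(Y)$ by \cite{CG}, that is, homology class $\sum_{i<j}a_i\wedge b_i\wedge a_j\wedge b_j$. The intersection of these two classes is $d\sum_{i\leq4}a_i\wedge b_i=d\mu_B$.

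(ii) Let $r\in e_1+2\Lambda$ with $h(r,r)>0$. For $\ell$ in the hypersurface $\B_r=\{\ell\perp r\}$, the map $\C/\cO\rightarrow A_\ell$, $w\mapsto wr$, is holomorphic, and $\theta$ has odd degree $h(r,r)$ on it. Its image is thus an elliptic curve of odd degree. The lines $\C r$, for $r\in e_1+2\Lambda$, are dense in $\mathbb{P}^4$, so the union of the $\B_r$ is dense in $\B$. We conclude by Theorem \ref{act}.

(iii) We may assume that the automorphism $g$ has odd prime order $p$. It acts nontrivially on $J(Y)$, since $\mathbb{P}(H^{2,1}(Y))$ is the space of hyperplanes of $\mathbb{P}^4$. Let $B\neq J(Y)$ be the image of $1+g+\dots+g^{p-1}$. Its complement $B'$ is the image of $1-g$, so $B\cap B'$ is killed by $p$ and $B$ has odd degree. If $B\neq0$, we apply (i).

If $B=0$, then $p-1$ divides $10$. For $p=11$, $Y$ is the Klein cubic \cite{Roulleau}, which also has an automorphism of order $5$, and the previous case applies. For $p=3$, the trace of $g$ on $H^3(Y)$ is $-5$, so the fixed locus of $g$ has Euler number $9$. Lift $g$ to a linear map of order $3$. If it does not fix the equation of $Y$, all its eigenspaces lie in $Y$ and the Euler number is $5$. So it fixes the equation, and its eigenspaces cut $Y$ along smooth cubics. An eigenspace of dimension $1,2,3,4$ contributes respectively $0,3,0,9$ to the Euler number. There is thus an eigenspace of dimension $4$, and $Y$ is cyclic.
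\cqfd

\end{document}
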